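\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\capa}{cap}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}

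\title[A Condition for Almost Periodicity]
{Szeg\H{o} Asymptotics on Cantor Sets:\\
A Necessary and Sufficient Condition for\\
Almost Periodic Jacobi Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E\subset\bbR$ be a regular compact set with rationally independent
harmonic measures. We prove that $E$ carries a regular measure with
asymptotically almost periodic Jacobi parameters if and only if $E$ obeys
Widom's condition and the direct Cauchy theorem. We deduce that the almost
periodicity conjecture for self-similar measures is false on almost every
self-similar Cantor set. The main step is to show that an almost periodic hull
is invariant under all continuous changes of weight.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

A century ago, Szeg\H{o} \cite{Sz} found the large $n$ behavior of the
orthonormal polynomials, $p_n$, for a wide class of measures on an interval.
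Given a probability measure $d\mu=f\,dx+d\mu_{\rm s}$ with compact infinite
support in $\bbR$, define its Jacobi parameters by
\begin{equation}\label{1.1}
xp_n(x)=a_{n+1}p_{n+1}(x)+b_{n+1}p_n(x)+a_np_{n-1}(x).
\end{equation}
If $\mu$ lives on $[-2,2]$ and $(4-x^2)^{-1/2}\log f$ is integrable, then
$z^np_n(z+z^{-1})$ converges in the unit disk. Damanik and Simon \cite{DS}
identified all parameters with $a_n\to1$, $b_n\to0$ for which this happens:
$\sum(a_n-1)^2+b_n^2$ must be finite, and $\sum\log a_n$ and $\sum b_n$ must
converge. In particular, Szeg\H{o}'s condition on $f$ is not necessary.

When the essential support, $E$, of $\mu$ has gaps, the parameters no longer
converge. Since the work of Widom \cite{W69}, the theory for such sets has been
built on the fact that they approach an almost periodic sequence instead. So
there is a question that comes before the one answered in \cite{DS}: for which
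sets is there an almost periodic limit at all? The known theory requires a
condition on $E$, due to Widom, which excludes all sets of measure zero. It has
been hoped that this condition, like Szeg\H{o}'s, is not needed. We will show
that, in the absence of arithmetic resonances, it is.

To state the result, we need some notation. Throughout, $E\subset\bbR$ is compact,
of positive capacity, and regular for the Dirichlet problem. Let
$\Omega=(\bbC\cup\{\infty\})\setminus E$, let $g$ be its Green's function with
pole at $\infty$, and let $\omega$ be the equilibrium measure of $E$. The gaps
$I_j=(e_j^-,e_j^+)$, $j=1,2,\dots$, are the bounded components of
$\bbR\setminus E$. Each contains one critical point, $c_j$, of $g$. Put
$E_j=E\cap(-\infty,e_j^-]$, let $h_j(z)$ be the harmonic measure of $E_j$ seen from
$z\in\Omega$, and let
\[
\omega_j=h_j(\infty)=\omega(E_j).
\]
We call $E$ \emph{independent} if $1,\omega_1,\omega_2,\dots$ are linearly
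independent over $\bbQ$. It is a \emph{Widom set} if
\begin{equation}\label{1.2}
\sum_j g(c_j)<\infty.
\end{equation}
For a character $\chi$ of $\pi_1(\Omega)$, let $M(\chi)$ be the supremum of
$\abs{F(\infty)}$ over multivalued analytic functions $F$ on $\Omega$ with
character $\chi$ and $\abs F\le1$. By results of Hayashi and Hasumi (see
\cite{Has,CSYZ}), a Widom set obeys the \emph{direct Cauchy theorem} (DCT) if and
only if $M$ is continuous. We take this as the definition.

A measure with essential support $E$ is \emph{regular} \cite{ST} if
$(a_1\cdots a_n)^{1/n}\to\capa(E)$. This says that $p_n$ grows like $e^{ng}$ to
exponential order, so it is a precondition for Szeg\H{o} asymptotics. The
parameters are \emph{asymptotically almost periodic} if they differ from Bohr
almost periodic sequences by $o(1)$.

\begin{theorem}\label{T1.1}
Let $E$ be independent. The following are equivalent:
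\begin{enumerate}
\item[\rm(i)] Some regular measure with essential support $E$ has asymptotically
almost periodic Jacobi parameters.
\item[\rm(ii)] Some two-sided almost periodic Jacobi matrix has spectrum $E$ and
Lyapunov exponent $g$.
\item[\rm(iii)] $E$ is a Widom set and obeys DCT.
\item[\rm(iv)] The Jacobi parameters of $\omega$ are asymptotically almost periodic.
\end{enumerate}
\end{theorem}

The new part is that (i) or (ii) implies (iii). Widom sets have positive Lebesgue
measure \cite{SY,Chr12}, so (i) fails for every independent set of measure zero.

This bears on a conjecture from the 1990s. On the basis of computations, Mantica
\cite{Man97,Man15} proposed that self-similar measures on Cantor sets have
asymptotically almost periodic parameters. Kr\"uger and Simon \cite{KrS} gave
numerical evidence for this in the case of the classical Cantor measure, and
discussed what a Szeg\H{o} theory based on it would look like. Fix $N\ge2$, and
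let $\Delta_N$ be the open simplex of vectors
$\br=(r_1,\dots,r_N,\ell_1,\dots,\ell_{N-1})$ with positive entries summing to $1$.
Let $E(\br)\subset[0,1]$ be the attractor of the maps
\begin{equation}\label{1.3}
F_i(x)=r_ix+\sum_{k<i}(r_k+\ell_k),\qquad i=1,\dots,N.
\end{equation}
The self-similar measures on $E(\br)$ are the probability measures with
$\mu=\sum w_i\,\mu\circ F_i^{-1}$, where $w_i>0$ and $\sum w_i=1$.

\begin{theorem}\label{T1.2}
For all $\br\in\Delta_N$ outside a meager set of Lebesgue measure zero, no regular
measure with essential support $E(\br)$ has asymptotically almost periodic Jacobi
parameters. In particular, no self-similar measure on $E(\br)$ has them, and
neither does the equilibrium measure.
\end{theorem}

The earlier results in the positive direction can be summarized as follows.

\begin{theorem}[Sodin--Yuditskii \cite{SY}, Peherstorfer--Yuditskii \cite{PY},
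Christiansen \cite{Chr19}]\label{T1.3}
Let $E$ be a Widom set with DCT. Let $\mu$ have essential support $E$, with
$\int\log f\,d\omega>-\infty$ and $\sum g(x_k)<\infty$, where the $x_k$ are its
mass points off $E$. Then $\mu$ is regular and its Jacobi parameters are
asymptotically almost periodic.
\end{theorem}

The first two papers state their results for homogeneous sets. Outside the Widom
class, almost periodic examples are known. The equilibrium measures of certain
real Julia sets, which have measure zero, have limit periodic parameters
(Bellissard--Bessis--Moussa \cite{BBM}, Peherstorfer--Volberg--Yuditskii
\cite{PVY}). There all the $\omega_j$ are rational. These examples show that
independence cannot be dropped from Theorem~\ref{T1.1}, and the theorem shows
that such examples depend on resonance.

Two results in the negative direction are closest to ours. Volberg and Yuditskii
\cite{VY} work within a class of independent Widom sets, and show that the failure
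of DCT destroys almost periodicity. They assume \eqref{1.2} from the start, since
their method rests on the Hardy spaces whose existence it guarantees \cite{W71}.
Christiansen, Simon, Yuditskii, and Zinchenko \cite{CSYZ} prove that an
independent set obeys \eqref{1.2} if the norms of its Chebyshev polynomials are
$O(\capa(E)^n)$. That hypothesis supplies bounded character automorphic functions.
Almost periodicity of $a_n$ does not supply them, since it gives no bound on
$a_1\cdots a_n/\capa(E)^n$. From both papers we take the idea of using independence
to reach every point of a torus.

Our proof uses no Hardy spaces. Let $\calH$ be the hull of an almost periodic
matrix as in (ii); its basic properties are collected in Section~\ref{s2}. In
Section~\ref{s3}, a degree argument shows that $\calH$ realizes every
configuration of Dirichlet eigenvalues in the gaps, and we single out
configurations that determine the matrix. Moving a Dirichlet eigenvalue amounts
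to a rational change of weight, so $\calH$ is invariant under such changes. In
Section~\ref{s4}, we conclude that it is invariant under all continuous changes
of weight, which then act as translations of the compact group $\calH$. In
Section~\ref{s5}, we compute these translations in terms of harmonic measure.
The result is the Abel map, which is thus forced to be continuous, and
Section~\ref{s6} reads off \eqref{1.2} and DCT. In Section~\ref{s7}, we prove that
almost every self-similar set is independent.

We do not settle the case of the middle thirds set itself. In Section~\ref{s8},
we show that the conjecture for it would imply a rational relation among its
harmonic measures, beyond those due to symmetry. Nor do we address weaker notions
of almost periodicity, such as that of Besicovitch.

\section{Almost Periodic Matrices}\label{s2}

In this section, we turn (i) and (ii) into a single working hypothesis. We assume
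from now on that $E$ has at least one gap, since Theorem~\ref{T1.1} is classical
for an interval.

Let $\calX$ be the set of two-sided Jacobi matrices,
\[
(J\psi)(n)=a_n\psi(n+1)+b_n\psi(n)+a_{n-1}\psi(n-1),
\]
with $a_n\ge0$ and $\sigma(J)\subset E$. It is important that some $a_n$ may
vanish. With the product topology, which is the strong operator topology, $\calX$
is compact. The shift $SJ$ has parameters $(a_{n+1},b_{n+1})$. We write
$\ell^2_{\le n}$ and $\ell^2_{\ge n}$ for the obvious subspaces of $\ell^2(\bbZ)$,
and $J_+$, $J_-$ for the compressions of $J$ to $\ell^2_{\ge1}$, $\ell^2_{\le-1}$.
Set
\[
m_\pm(z)=\langle\delta_{\pm1},(J_\pm-z)^{-1}\delta_{\pm1}\rangle,\qquad
G(z)=\langle\delta_0,(J-z)^{-1}\delta_0\rangle,
\]
so that
\begin{equation}\label{2.1}
-G(z)^{-1}=z-b_0+a_0^2m_+(z)+a_{-1}^2m_-(z).
\end{equation}

If $J\in\calX$ is almost periodic, its hull, $\calH$, is the closure of its
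shifts. It is a compact abelian group, written additively, on which $S$ is
translation by an element $\tau$ with dense multiples. Let $\bbE$ denote
integration against Haar measure. The density of states, $k$, and the Lyapunov
exponent, $\gamma$, are given by
\[
\int\varphi\,dk=\bbE\langle\delta_0,\varphi(J)\delta_0\rangle,\qquad
\gamma(z)=\int\log\abs{x-z}\,dk(x)-\bbE\log a_0 .
\]
We will use the Thouless formula in the form
\begin{equation}\label{2.2}
\bbE\log m_+(z)=-\int\log(x-z)\,dk(x),\qquad \Ima z>0,
\end{equation}
with principal branches. It does not require $a_n>0$. Indeed, by Cramer's rule,
the product over $1\le n\le L$ of the $m$-functions of the truncations
$J_{[n,L]}$ is $\det(J_{[1,L]}-z)^{-1}$, and \eqref{2.2} follows as $L\to\infty$.

\begin{definition}
$\calA$ is the set of almost periodic $J\in\calX$ with
$\bbE\log a_0\ge\log\capa(E)$.
\end{definition}

\begin{proposition}\label{P2.1}
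If $J\in\calA$, then $k=\omega$, $\bbE\log a_0=\log\capa(E)$, $\gamma=g$, and
$\sigma(J)=E$. Condition {\rm(ii)} of Theorem~\ref{T1.1} is equivalent to
$\calA\ne\emptyset$, and {\rm(i)} implies {\rm(ii)}.
\end{proposition}

\begin{proof}
Let $z=x+iy$ with $y>0$. Since $m_+^{-1}=b_1-z-a_1^2\,m_+\circ S$, we have
$\Ima m_+=\abs{m_+}^2(y+a_1^2\Ima m_+\circ S)$. Taking logarithms and using
\eqref{2.2} gives
\begin{equation}\label{2.3}
\bbE\log\biggl(1+\frac{y}{a_0^2\Ima m_+(z)}\biggr)=2\gamma(z).
\end{equation}
So $\gamma\ge0$, and $\int\log\abs{x-z}\,dk\ge\log\capa(E)$ on $\bbC\setminus E$.
The function $\int\log\abs{x-z}\,dk-\log\capa(E)-g(z)$ is harmonic on $\Omega$,
has nonnegative $\liminf$ at $E$, and vanishes at $\infty$. Hence it is zero, and
$k=\omega$. Now $\gamma=g+\log\capa(E)-\bbE\log a_0\ge0$, and letting $z\to E$ shows
that $\bbE\log a_0=\log\capa(E)$. Also $\sigma(J)\supset\operatorname{supp}\omega=E$.
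Conversely, if $\gamma=g$, the expansion at $\infty$ gives
$\bbE\log a_0=\log\capa(E)$.

Suppose (i) holds, and let $J$ be the two-sided almost periodic matrix that the
parameters of $\mu$ approach. It is a right limit of those parameters, so
$\sigma(J)\subset E$. Regularity gives $\log\capa(E)\le\bbE\log(a_0+\varepsilon)$
for all $\varepsilon>0$. Thus $J\in\calA$.
\end{proof}

\begin{proposition}\label{P2.2}
Every $J\in\calA$ is reflectionless, that is, for Lebesgue a.e.\ $x\in E$,
\begin{equation}\label{2.4}
\Real G(x+i0)=0,\qquad a_0^2\Ima m_+(x+i0)=a_{-1}^2\Ima m_-(x+i0).
\end{equation}
\end{proposition}

\begin{proof}
We may suppose $\abs E>0$. We follow Kotani theory \cite{Sim83}. Let
\[
G_\omega(z)=\int\frac{d\omega(x)}{x-z}.
\]
Since $g$ is continuous and vanishes on $E$,
\begin{equation}\label{2.5}
g(x+iy)=\int_0^y\Ima G_\omega(x+is)\,ds,\qquad x\in E.
\end{equation}
So $g(x+iy)/y$ stays bounded as $y\downarrow0$ for a.e.\ $x\in E$. By \eqref{2.3},
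Fatou's lemma, and Fubini's theorem, some element of $\calH$ has
$\Ima m_+(x+i0)>0$ for a.e.\ $x\in E$. Remling's theorem \cite{Rem} says that every
right limit of such a half-line matrix obeys \eqref{2.4}. Every element of $\calH$
is such a right limit.
\end{proof}

\section{Dirichlet Points}\label{s3}

We now show that a hull contains matrices with arbitrarily prescribed Dirichlet
eigenvalues, and that certain prescriptions determine the matrix.

\begin{definition}
For $J\in\calX$ and $\lambda$ in a gap, let $v_\lambda=(J-\lambda)^{-1}\delta_0$.
We call $\lambda$ a \emph{right point} of $J$ if $v_\lambda\in\ell^2_{\ge1}$, and a
\emph{left point} if $v_\lambda\in\ell^2_{\le-1}$.
\end{definition}

No $\lambda$ is both. If $\lambda$ is a right point, then $J_+v_\lambda=\lambda
v_\lambda$ and $a_0v_\lambda(1)=1$. Conversely, if $J_+\psi=\lambda\psi$ with
$\psi\neq0$, then $(J-\lambda)\psi=a_0\psi(1)\delta_0$, which is nonzero as
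$\lambda\notin\sigma(J)$. So the right points are the eigenvalues of $J_+$ in the
gaps, and they are the poles there of both $m_+$ and $a_0^2m_+$. The same holds for
left points and $J_-$. Each right point is a zero of $G$, which is strictly
increasing on gaps, so a gap contains at most one. Define
\[
\Theta_j(J)=\exp\biggl(2\pi i\,\frac{\lambda-e_j^-}{\abs{I_j}}\biggr)
\]
if $J$ has a right point $\lambda\in I_j$, and $\Theta_j(J)=1$ otherwise.

The function $\Theta_j$ is continuous on $\calX$. Indeed, being a right (or left)
point is a closed condition on $(J,\lambda)\in\calX\times I_j$. On the other hand,
if $\lambda$ is a right point of $J$ and $J'$ is close to $J$, then by strong
convergence $J'_+$ has spectrum near $\lambda$, and this spectrum is discrete.

\begin{definition}
A \emph{configuration} is a sequence $x=(x_j)$ with $x_j\in I_j$. It is
\emph{special} if $x_j=c_j$ for all but finitely many $j$.
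\end{definition}

\begin{proposition}\label{P3.1}
If $x$ is special, at most one $J\in\calA$ has every $x_j$ as a right point.
\end{proposition}

\begin{proof}
Let $J$ be such a matrix. By \eqref{2.4}, $\arg G(\,\cdot+i0)=\pi/2$ a.e.\ on $E$.
The argument is $\pi$ on $(e_j^-,x_j)$ and to the right of $E$, and it is $0$ on
$(x_j,e_j^+)$ and to the left of $E$. By the classical product formula for
$G_\omega$ (see, e.g., \cite{SY}), the same is true of $G_\omega$, with $c_j$ in
place of $x_j$. Both functions behave like $-1/z$ at infinity, so the exponential
Herglotz representation gives
\begin{equation}\label{3.1}
G(z)=G_\omega(z)\prod_j\frac{z-x_j}{z-c_j},
\end{equation}
where the product is finite.

Let $\rho$ be the measure representing the Herglotz function $-1/G$. By
\eqref{2.1}, $\rho=\rho_++\rho_-$, where $\rho_+$ and $\rho_-$ represent
$a_0^2m_+$ and $a_{-1}^2m_-$. The singular part of $\rho$ is carried by the points
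$t$ with $G(t+iy)\to0$ as $y\downarrow0$. No $t\in E$ has this property. For $g$
dominates the Green's function of the convex hull of $E$, so $g(t+iy)\ge Cy$ for
small $y$ and some $C>0$. By \eqref{2.5}, $G_\omega(t+iy)\not\to0$, and we apply
\eqref{3.1}.

So $\rho$ is absolutely continuous on $E$, and $\rho_+=\rho/2$ there by
\eqref{2.4}. Off $E$, $\rho$ consists of atoms at the $x_j$. These belong entirely
to $\rho_+$, since $x_j$ is not a left point. Thus $x$ determines $\rho_+$.
Either there are infinitely many gaps or $\abs E>0$, so $\rho_+$ has infinite
support. It therefore determines $a_n$ and $b_n$ for all $n\ge1$. An almost periodic
sequence is determined by its restriction to a half-line.
\end{proof}

From here to the end of Section~\ref{s6}, we assume that $E$ is independent, and
we fix the hull $\calH$ of an element of $\calA$. Note that $\calH\subset\calA$.

\begin{theorem}\label{T3.2}
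For each $j$, there is a character $\chi_j$ of $\calH$ with
$\chi_j(\tau)=e^{2\pi i\omega_j}$. For every configuration $x$, some $J\in\calH$
has every $x_j$ as a right point.
\end{theorem}

\begin{proof}
The first step is a form of the gap labelling argument of Johnson and Moser
\cite{JM}. Let
\[
\kappa_j(J)=\frac1{\pi\abs{I_j}}\int_{I_j}\arg m_+(t+i0)\,dt .
\]
This is continuous in $J$, since $\arg m_+$ is a bounded harmonic function that
depends continuously on $J$. By \eqref{2.2} and $k=\omega$, $\bbE\kappa_j=\omega_j$.
In $I_j$, the poles of $m_+$ are the right points of $J$, and its zeros are the
right points of $SJ$. From left to right, the integrand jumps from $0$ to $\pi$ at
a pole and from $\pi$ to $0$ at a zero. Hence
\begin{equation}\label{3.2}
\Theta_j(SJ)=\Theta_j(J)\,e^{2\pi i\kappa_j(J)} .
\end{equation}

Fix $J\in\calH$. For $n\le t\le n+1$, put
$\Phi(t)=\Theta_j(S^nJ)\exp[2\pi i(t-n)\kappa_j(S^nJ)]$. By \eqref{3.2}, $\Phi$ is a
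continuous almost periodic function on $\bbR$ of modulus one. By Bohr's theorem
(see \cite{JT}), its argument is a linear function plus a bounded one. So
$\sum_{l<n}\kappa_j(S^lJ)-n\omega_j$ is bounded in $n$. The Gottschalk--Hedlund
theorem \cite{GH} then provides a continuous real $\psi_j$ on $\calH$ with
$\kappa_j-\omega_j=\psi_j\circ S-\psi_j$. By \eqref{3.2}, $\Theta_je^{-2\pi i\psi_j}$
is a continuous eigenfunction of $S$ with eigenvalue $e^{2\pi i\omega_j}$. After
adding a constant to $\psi_j$, it is a character $\chi_j$, and
\begin{equation}\label{3.3}
\Theta_j=\chi_j\,e^{2\pi i\psi_j}.
\end{equation}

Consider the first $d$ gaps. By independence, $\chi_1,\dots,\chi_d$ generate a free
abelian group of rank $d$. Since $\bbR^d$ is divisible, the map sending $\chi_j$ to
the $j$th basis vector extends to a homomorphism from the dual group of $\calH$ to
$\bbR^d$. By duality, there is a continuous $\iota:\bbR^d\to\calH$ with
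$\chi_j(\iota(s))=e^{2\pi is_j}$ for $j\le d$. The map
$s\mapsto(s_j+\psi_j(\iota(s)))_{j\le d}$ is a bounded continuous perturbation of
the identity, so it is onto by Brouwer's theorem. By \eqref{3.3},
$(\Theta_1,\dots,\Theta_d)$ takes every value on $\calH$. By compactness, all the
$\Theta_j$ can be prescribed at once.
\end{proof}

For special $x$, we write $J_x$ for the unique element of $\calA$ with right points
$x_j$. We have just shown that
\begin{equation}\label{3.4}
J_x\in\calH\quad\text{for every special }x.
\end{equation}

\section{Changing the Weight}\label{s4}

On a half-line, one can multiply the spectral measure by $e^\varphi$ and ask for
the new Jacobi matrix. We need the two-sided analog, which is the $QR$ form of the
Toda flows (see Deift--Li--Tomei \cite{DLT}). Let $C(E)$ be the space of real
continuous functions on $E$.

Given $J\in\calX$ and $\varphi\in C(E)$, put $T=e^{\varphi(J)/2}$ and
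$N_n=T\ell^2_{\le n}$. As $T$ is invertible, there is a unique orthonormal basis
$\{\delta_n^\varphi\}$ with $\delta_n^\varphi\in N_n\ominus N_{n-1}$ and
\begin{equation}\label{4.1}
T\delta_n\in R_n\delta_n^\varphi+N_{n-1},\qquad R_n>0.
\end{equation}
Since $JN_n\subset N_{n+1}$, the matrix of $J$ in this basis is tridiagonal. We call
it $J^\varphi$. Replacing $T$ by its product with a unitary function of $J$ changes
neither $J^\varphi$ nor $R_n$. So for
\begin{equation}\label{4.2}
\varphi_\lambda(x)=\log\abs{x-\lambda}^2,\qquad\lambda\in\bbC\setminus E,
\end{equation}
we may compute $J^{\pm\varphi_\lambda}$ using $T=(J-\lambda)^{\pm1}$.

\begin{proposition}\label{P4.1}
The map $(J,\varphi)\mapsto J^\varphi$ is a continuous action of $C(E)$ on $\calX$.
It commutes with $S$ and preserves $\calA$, and constants act trivially. If
$R_0(s)$ is the value of $R_0$ for $s\varphi$, then
\begin{equation}\label{4.3}
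\frac{d}{ds}\log R_0(s)^2=\langle\delta_0,\varphi(J^{s\varphi})\delta_0\rangle .
\end{equation}
\end{proposition}

\begin{proof}
Comparing the $\delta^\varphi_{n+1}$ components of $JT\delta_n=TJ\delta_n$ gives
\begin{equation}\label{4.4}
a_n^\varphi=a_nR_{n+1}/R_n .
\end{equation}
As $J^\varphi$ is unitarily equivalent to $J$, it lies in $\calX$. The group law
follows from $e^{\psi(J)/2}e^{\varphi(J)/2}=e^{(\varphi+\psi)(J)/2}$. The statements
about $S$ and constants are clear.

Let $P$ be the projection onto $\ell^2_{\le0}$, and let
$w=(Pe^{\varphi(J)}P)^{-1}\delta_0\in\ell^2_{\le0}$. Then $Tw\in N_0\ominus N_{-1}$
and $\|Tw\|^2=w(0)$. So
\[
R_0^{-2}=\langle\delta_0,(Pe^{\varphi(J)}P)^{-1}\delta_0\rangle,\qquad
\delta_0^\varphi=R_0Tw .
\]
Now $e^{\varphi(J)}$ is strongly continuous in $(J,\varphi)$, and is bounded below
by $e^{-\|\varphi\|_\infty}$. Hence $R_0$ and $\delta_0^\varphi$ are continuous, and
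so is $J^\varphi$. Differentiating the formula for $R_0^{-2}$ gives \eqref{4.3}.

A continuous map commuting with $S$ preserves almost periodicity, and takes Haar
measure on a hull to Haar measure on the image hull. By \eqref{4.4}, $\bbE\log a_0$
is unchanged, so $\calA$ is preserved.
\end{proof}

The next lemma expresses the classical commutation method (compare
Gesztesy--Simon--Teschl \cite{GST}) in a form that allows $a_n=0$.

\begin{lemma}\label{L4.2}
Let $\lambda\in I_j$ be a right point of $J\in\calX$.
\begin{enumerate}
\item[\rm(a)] If $\lambda'\in I_j$ and
$\varphi=\frac12(\varphi_{\lambda'}-\varphi_\lambda)$, then $\lambda'$ is a right
point of $J^\varphi$, and so is each right point of $J$ in another gap.
\item[\rm(b)] The matrix $S(J^{-\varphi_\lambda})$ has $\lambda$ as a left point. It
retains the right and left points of $J$ in the other gaps.
\end{enumerate}
\end{lemma}

\begin{proof}
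We use the resolvent identity
$(J-\lambda)^{-1}v_\nu=(v_\lambda-v_\nu)/(\lambda-\nu)$.

(a) Here $T^2=(J-\lambda')(J-\lambda)^{-1}=1+(\lambda-\lambda')(J-\lambda)^{-1}$. So
$T^2\delta_0\in\ell^2_{\ge0}$, which says that $T\delta_0\perp N_{-1}$. Thus
$\delta_0^\varphi$ is a multiple of $T\delta_0$. Consequently, $\nu$ is a right
point of $J^\varphi$ exactly when $Tv_\nu\perp N_0$, that is, when
$T^2v_\nu\in\ell^2_{\ge1}$. This holds for $\nu=\lambda'$, since
$T^2v_{\lambda'}=v_\lambda$. It holds for the other right points of $J$ by the
resolvent identity.

(b) Use $N_n=(J-\lambda)^{-1}\ell^2_{\le n}$. We have $\delta_0\in N_1$, and
$\delta_0\perp N_0$ because $v_\lambda\in\ell^2_{\ge1}$. So, up to sign, $\delta_0$ is
the basis vector at site $0$ of $S(J^{-\varphi_\lambda})$. The sites to its left
span $N_0$, and those to its right span $N_1^\perp=(J-\lambda)\ell^2_{\ge2}$.

Thus $\nu$ is a left point of the new matrix exactly when
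$(J-\lambda)v_\nu=\delta_0+(\nu-\lambda)v_\nu$ lies in $\ell^2_{\le0}$. This holds
if $\nu=\lambda$ or $\nu$ is a left point of $J$. If $\nu\ne\lambda$ is a right
point of $J$, then $w=(J-\lambda)^{-1}v_\nu\in\ell^2_{\ge1}$ by the resolvent
identity. Moreover, $a_0w(1)=v_\nu(0)=0$ and $a_0\neq0$. So $w\in\ell^2_{\ge2}$,
that is, $v_\nu\in N_1^\perp$.
\end{proof}

The following rigidity statement is the heart of the paper.

\begin{theorem}\label{T4.3}
There is a continuous homomorphism $t:C(E)\to\calH$ with
\begin{equation}\label{4.5}
J^\varphi=J+t(\varphi)\qquad\text{for all }J\in\calH,\ \varphi\in C(E),
\end{equation}
where $+$ is the group operation of $\calH$.
\end{theorem}

\begin{proof}
Let $\calV$ be the set of $\varphi$ that map some element of $\calH$ into $\calH$.
The map $J\mapsto J^\varphi$ is continuous and commutes with $S$, and all orbits in
$\calH$ are dense. So each $\varphi\in\calV$ acts on $\calH$ as a translation. It
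follows that $\calV$ is a closed subgroup of $C(E)$, and that \eqref{4.5} defines a
continuous homomorphism on $\calV$. We must show $\calV=C(E)$.

Let $\lambda,\lambda'\in I_j$ and $\varphi=\frac12(\varphi_{\lambda'}-\varphi_\lambda)$.
Pick special configurations $x,x'$ that agree except that $x_j=\lambda$ and
$x'_j=\lambda'$. By Lemma~\ref{L4.2}(a), $J_x^\varphi$ has right points $x'$, and by
Proposition~\ref{P4.1}, it lies in $\calA$. By Proposition~\ref{P3.1},
\begin{equation}\label{4.6}
J_x^\varphi=J_{x'} .
\end{equation}
So $\varphi\in\calV$ by \eqref{3.4}.

Take $\lambda'=\lambda-s/n$, multiply $\varphi$ by $n$, and let $n\to\infty$. We find
that $\calV$ contains the function $s/(\,\cdot-\lambda)$ for each real $s$. Hence it
contains the closed real span of the functions $(\,\cdot-\lambda)^{-1}$,
$\lambda\in I_j$. A signed measure on $E$ annihilating all of these has a Cauchy
transform that vanishes on $I_j$, and so on the connected set $\bbC\setminus E$.
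Such a measure is zero, so the span is $C(E)$.
\end{proof}

\section{The Abel Map}\label{s5}

Our next task is to compute $t(\varphi_\lambda)$. We will see that its coordinates
are harmonic in $\lambda$, so it is enough to know their boundary values.

\begin{proposition}\label{P5.1}
As $\lambda\in\bbC\setminus E$ approaches $E$, $t(\varphi_\lambda)\to\tau$.
\end{proposition}

\begin{proof}
Use $T=J-\lambda$ in \eqref{4.1}, and call the resulting basis $\{\eta_n\}$. Since
$N_{n-1}\subset\ell^2_{\le n}$, taking the $\delta_{n+1}$ component of \eqref{4.1}
gives $\eta_n(n+1)=a_n/R_n$. Therefore
\begin{equation}\label{5.1}
\|\eta_n-\delta_{n+1}\|^2=2\Bigl(1-\frac{a_n}{R_n}\Bigr)\le2\log\frac{R_n}{a_n}.
\end{equation}
By Theorem~\ref{T4.3}, $J\mapsto J^{s\varphi_\lambda}$ preserves Haar measure.
Integrating \eqref{4.3} over $\calH$ and over $0\le s\le1$, we get
$\bbE\log R_0=\int\log\abs{x-\lambda}\,d\omega(x)$. By Proposition~\ref{P2.1} and
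\eqref{5.1},
\[
\bbE\|\eta_n-\delta_{n+1}\|^2\le2g(\lambda).
\]

The matrix of $J$ in the basis $\{\eta_n\}$ is $J^{\varphi_\lambda}$, and in the basis
$\{\delta_{n+1}\}$ it is $SJ$. As $g(\lambda)\to0$, each entry of
$J^{\varphi_\lambda}$ thus converges in $L^2(\calH)$ to that of $SJ$. If $\tau'$ is a
limit point of $t(\varphi_\lambda)$, it follows that $J+\tau'=J+\tau$ for a.e.\
$J\in\calH$. So $\tau'=\tau$.
\end{proof}

\begin{theorem}\label{T5.2}
The $\chi_j$ generate the dual group of $\calH$. For real $s$ and
$\lambda\in\bbC\setminus E$,
\begin{equation}\label{5.2}
\chi_j\bigl(t(s\varphi_\lambda)\bigr)=\exp\bigl[2\pi is(\omega_j-h_j(\lambda))\bigr].
\end{equation}
\end{theorem}

\begin{proof}
Let $\chi$ be any character of $\calH$, and write $\chi(\tau)=e^{2\pi i\theta}$. Then
$\chi\circ t$ is a continuous character of the Banach space $C(E)$. So there is a
real signed measure $\sigma$ on $E$ with
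\[
\chi(t(\varphi))=\exp\Bigl(2\pi i\int\varphi\,d\sigma\Bigr).
\]
Constants act trivially, so $\sigma(E)=0$. Hence
\[
u(\lambda)=\theta-\int\varphi_\lambda\,d\sigma
\]
is harmonic on $\Omega$, with $u(\infty)=\theta$ and $u(\bar\lambda)=u(\lambda)$.

By Proposition~\ref{P5.1}, the distance from $u(\lambda)$ to $\bbZ$ tends to zero as
$\lambda\to E$. If $D$ is a small disk centered on $E$, then $u$ is within $\frac14$ of
a single integer on the upper half of $D$, by connectedness. By symmetry and
continuity, it is within $\frac14$ of that integer on all of $D\setminus E$. So $u$
extends continuously to $E$, with integer boundary values $u|_E$, and
\begin{equation}\label{5.3}
\theta=\int u|_E\,d\omega .
\end{equation}

A continuous integer valued function on $E$ is a finite integer combination of $1$
and the indicator functions of the $E_j$. By \eqref{5.3}, $\theta$ is an integer
combination of $1$ and the $\omega_j$. Since a character is determined by its value
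at $\tau$, the $\chi_j$ generate the dual group. Now take $\chi=\chi_j$ and
$\theta=\omega_j$. By \eqref{5.3} and independence, $u|_E$ is the indicator function
of $E_j$. So $u=h_j$, which gives \eqref{5.2}.
\end{proof}

Applying \eqref{4.6} to one gap at a time, we obtain the Abel map in the form
familiar from \cite{SY}. Let $c=(c_j)$.

\begin{corollary}\label{C5.3}
For every special $x$ and every $l$,
\begin{equation}\label{5.4}
\chi_l(J_x)=\chi_l(J_c)\exp\Bigl[\pi i\sum_j\bigl(h_l(c_j)-h_l(x_j)\bigr)\Bigr].
\end{equation}
\end{corollary}

\section{A Necessary and Sufficient Condition\\ for Almost Periodicity}\label{s6}

We can now prove Theorem~\ref{T1.1}. The left side of \eqref{5.4} is continuous on a
compact group, and this restricts the sum on the right.

\begin{theorem}\label{T6.1}
If $E$ is independent and $\calA\ne\emptyset$, then $E$ is a Widom set.
\end{theorem}

\begin{proof}
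Let $x^{(n)}$ be special configurations with $x_j^{(n)}=c_j$ for $j\le n$. Any limit
point of $J_{x^{(n)}}$ lies in $\calH$ and has every $c_j$ as a right point. By
Proposition~\ref{P3.1},
\begin{equation}\label{6.1}
J_{x^{(n)}}\to J_c .
\end{equation}

If $I_j$ lies to the right of $I_1$, then $h_1$ vanishes at both its ends. So as $x_j$
runs over $I_j$, $h_1(c_j)-h_1(x_j)$ takes every value in $[0,h_1(c_j))$. Suppose that
the sum of $h_1(c_j)$ over these gaps diverges. Then for each $n$, we can choose
$x^{(n)}$ as above with
\[
\sum_j\bigl(h_1(c_j)-h_1(x_j^{(n)})\bigr)=1 .
\]
By \eqref{5.4}, $\chi_1(J_{x^{(n)}})=-\chi_1(J_c)$, contradicting \eqref{6.1}. So that
sum converges. In the same way, $\sum(1-h_1(c_j))$ converges when taken over the gaps
to the left of $I_1$.

Both $h_1$ and $1-h_1$ are positive harmonic functions on $\Omega$, and $g$ vanishes on
$E$. By the maximum principle, $g\le C\min(h_1,1-h_1)$ on a disk containing $E$. This
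gives \eqref{1.2}.
\end{proof}

\begin{theorem}\label{T6.2}
If $E$ is independent and $\calA\ne\emptyset$, then $E$ obeys DCT.
\end{theorem}

\begin{proof}
We use Blaschke products with at most one zero in each gap, as in \cite{W69,CSYZ}. Let
$Y$ be the product of the circles obtained from the closed gaps by identifying their
two ends. Define
\[
B:Y\to\prod_l\bbR/\bbZ,\qquad B(y)_l=\sum_jh_l(y_j)\bmod1 .
\]
Apply the maximum principle inside a curve surrounding $E_l$, and inside one
surrounding $E\setminus E_l$. It shows that on $I_j$, $j\ne l$, $h_l$ differs from its
common integer value at the ends by at most $C_lg(c_j)$. By Theorem~\ref{T6.1}, the
series converges uniformly mod $1$, and $B$ is continuous.

Characters of $\pi_1(\Omega)$ are parametrized by their values on loops around the
$E_l$. With a suitable orientation of the loops, $B(y)$ is the character of the
Blaschke product with modulus $\exp(-\sum_jg(z,y_j))$. Here $g(\cdot,y_j)$ is the
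Green's function with pole at $y_j$, and endpoints contribute nothing. Thus
\begin{equation}\label{6.2}
M(B(y))\ge\exp\Bigl(-\sum_jg(y_j)\Bigr).
\end{equation}

The map $B$ is onto. Indeed, put $y_j$ at an endpoint for $j>d$, and keep only the
coordinates $l\le d$. As $y_j$ crosses $I_j$, $h_l(y_j)$ changes by $-1$ if $l=j$ and
by $0$ otherwise. So we have a map of $d$-dimensional tori of degree $\pm1$, which is
onto. Now use compactness.

We claim that $B(y)=0$ only if every $y_j$ is an endpoint. Suppose instead that
$B(y)=0$ and that $\lambda_1,\lambda_2,\dots$ is a nonempty list of those $y_j$ that
are interior. By Theorem~\ref{T3.2}, some $J\in\calH$ has all the $\lambda_i$ as right
points. Apply Lemma~\ref{L4.2}(b) successively at $\lambda_1,\dots,\lambda_n$. By
\eqref{4.5}, the result is
\[
J_n=J+\sum_{i\le n}\bigl(\tau-t(\varphi_{\lambda_i})\bigr),
\]
and it has $\lambda_1$ as a left point. By \eqref{5.2},
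\[
\chi_l(J_n)=\chi_l(J)\exp\Bigl(2\pi i\sum_{i\le n}h_l(\lambda_i)\Bigr)\to\chi_l(J)
\]
as $n$ exhausts the list. The $\chi_l$ generate the dual group, so $J_n\to J$. Then
$\lambda_1$ is both a left and a right point of $J$, which is impossible. This proves
the claim.

Now let $\xi_n$ be characters of $\pi_1(\Omega)$ tending to the identity, and pick
$y^{(n)}$ with $B(y^{(n)})=\xi_n$. By the claim, each limit point of $y^{(n)}$ consists
of endpoints. By \eqref{1.2} and dominated convergence, $\sum_jg(y_j^{(n)})\to0$. So
$M(\xi_n)\to1$ by \eqref{6.2}. Finally, multiplying functions shows that
$M(\chi)M(\xi)\le M(\chi\xi)\le M(\chi)/M(\xi^{-1})$. Hence $M$ is continuous
everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
Proposition~\ref{P2.1} gives (i) $\Rightarrow$ (ii). Together with
Theorems~\ref{T6.1} and \ref{T6.2}, it gives (ii) $\Rightarrow$ (iii). On $E$,
$\omega$ dominates the equilibrium measure of the convex hull of $E$, so its density
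is bounded below there. So if (iii) holds, Theorem~\ref{T1.3} applies to $\omega$ and
gives both (iv) and (i). Since $\omega$ is always regular \cite{ST}, (iv)
$\Rightarrow$ (i).
\end{proof}

\begin{remarks}
1. By Theorem~\ref{T5.2}, the frequency module of any matrix as in (ii) is generated
by $1$ and the $\omega_j$.

\smallskip
2. Suppose an almost periodic Jacobi matrix has a regular spectrum $E$ of measure
zero, and Lyapunov exponent $g$. Then its gap labels and $1$ must be rationally
dependent.
\end{remarks}

\section{Self-Similar Sets}\label{s7}

To deduce Theorem~\ref{T1.2}, we show that $E(\br)$ is independent for almost every
$\br$. The harmonic measures are analytic in $\br$, and they become explicit when the
gaps close up.

Each $E(\br)$ is uniformly perfect, and so regular for the Dirichlet problem
\cite{Pom}. For a word $w$, let $F_w$ be the corresponding composition of the maps
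\eqref{1.3}. The gaps of $E(\br)$ are the images under the $F_w$ of the $N-1$ gaps
between the intervals $F_i([0,1])$. We label them by $j=(w,i)$, $1\le i\le N-1$,
independently of $\br$.

\begin{lemma}\label{L7.1}
Each $\omega_j(\br)$ is real analytic on $\Delta_N$.
\end{lemma}

\begin{proof}
Fix $\br_0$, and write $F_i^0$, $E^0$, $\Omega^0$ for the objects attached to it. Let
$D$ be an open disk centered at $\frac12$ with radius slightly above $\frac12$. The
closed disks $F_i^0(\overline D)$ are disjoint and lie in $D$. Choose smooth cutoffs
$\zeta_i$ with disjoint supports in $D$, with $\zeta_i=1$ near $F_i^0(\overline D)$.
Put
\[
\Phi_\br(z)=z+\sum_i\zeta_i(z)\bigl(F_i\circ(F_i^0)^{-1}(z)-z\bigr).
\]
This is affine in $\br$, and is a diffeomorphism of $\bbC$ for $\br$ near $\br_0$. Let
$A=\overline D\setminus\bigcup_iF_i^0(D)$. Define $\Psi_\br$ to be the identity off
$D$, and
\[
\Psi_\br=F_w\circ\Phi_\br\circ(F_w^0)^{-1}\quad\text{on }F_w^0(A).
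\]
The definitions agree near the circles where the pieces meet. So $\Psi_\br$ is a
diffeomorphism of $\Omega^0$ onto the complement of $E(\br)$, and it extends to a
homeomorphism of the sphere that respects the labels of the gaps.

The Dirichlet integral pulls back under $\Psi_\br$ to
$\int\nabla u\cdot Q_\br\nabla u$, with a matrix function $Q_\br$. The $F_w$ are real
dilations composed with translations, so $Q_\br(F_w^0(z))=Q_\br(z)$ for $z\in A$. It
follows that $\br\mapsto Q_\br$ is real analytic with values in $L^\infty$, and is
uniformly positive definite, near $\br_0$.

Let $H$ be the completion of $C_c^\infty(\Omega^0)$ in the Dirichlet norm; recall that
$\infty\in\Omega^0$. Since $E^0$ has positive capacity, $H$ embeds in $L^2_{\rm loc}$.
Fix $u\in C_c^\infty(D)$ equal to $1$ near $E^0_j$ and to $0$ near
$E^0\setminus E^0_j$. By the Dirichlet principle, $h_j\circ\Psi_\br=u+v_\br$, where
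$v_\br$ minimizes $\int\nabla(u+v)\cdot Q_\br\nabla(u+v)$ over $v\in H$. The Euler
equation is linear in $v$, with an invertible operator that is analytic in $\br$. So
$\br\mapsto v_\br\in H$ is real analytic. Finally, $v_\br$ is harmonic off $\overline D$,
so $\omega_j(\br)=v_\br(\infty)$ is its mean over a fixed annulus. That is a bounded
functional on $H$.
\end{proof}

Fix $0=q_0<q_1<\dots<q_N=1$, and let $p_i=q_i-q_{i-1}$. Consider the path $\br(s)$,
$0<s<1$, with $r_i=sp_i$ and $\ell_i=(1-s)/(N-1)$. At $s=1$, the maps become
$F_i^*(x)=q_{i-1}+p_ix$, whose images tile $[0,1]$. The gap $j=(w,i)$ shrinks to the
point
\[
t_j=F_w^*(q_i),
\]
and these points are distinct.

\begin{lemma}\label{L7.2}
As $s\uparrow1$, $\omega_j(\br(s))\to\pi^{-1}\arccos(1-2t_j)$.
\end{lemma}

\begin{proof}
Let $\nu$ be the arcsine law on $[0,1]$. Let $\Pi_s$ send a point of $[0,1]$ to the
point of $E(\br(s))$ with the same address. It is defined off a countable set, is
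increasing, and tends pointwise to the identity.

Any interval $[x,y]\subset[0,1]$ contains a tile $F_w^*([0,1])$ of length
$L\ge C\abs{x-y}$, where $C=\frac12\min p_i$. If $s\ge\max p_i$, then $s^{\abs w}\ge L$,
and so
\[
1\ge\abs{\Pi_s(x)-\Pi_s(y)}\ge s^{\abs w}L\ge C^2\abs{x-y}^2 .
\]
By dominated convergence, the logarithmic energy of $\nu\circ\Pi_s^{-1}$ tends to that
of $\nu$. The equilibrium measure of $E(\br(s))$ has no larger energy than
$\nu\circ\Pi_s^{-1}$. By lower semicontinuity, each of its weak limit points minimizes
the energy on $[0,1]$, and so equals $\nu$. Since $\nu$ has no atoms, the lemma follows.
\end{proof}

\begin{lemma}\label{L7.3}
Let $u_1,\dots,u_d\in\bbQ[X]$ be distinct nonconstant polynomials with leading
coefficients $\pm2$ and $u_i(0)=1$. Let $p$ be a real transcendental number with
$\abs{u_i(p)}<1$ for all $i$. Then $\pi$ and the numbers $\theta_i=\arccos u_i(p)$ are
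linearly independent over $\bbQ$.
\end{lemma}

\begin{proof}
Let $K=\bbQ(p)\cong\bbQ(X)$. The number $z_i=\exp(\sqrt{-1}\,\theta_i)$ is not real,
and it solves $z^2-2u_i(p)z+1=0$. So $K(z_i)$ is a quadratic extension of $K$, in which
the conjugate of $z_i$ is $z_i^{-1}$.

We claim that these fields are distinct. Suppose $K(z_1)=K(z_2)$, and let
$d_i=\deg u_i$. Since $u_1^2-1$ is a square in the Laurent series field
$\bbQ((X^{-1}))$, our field embeds there. After inverting $z_1$ or $z_2$ if necessary,
$z_i=\pm4X^{d_i}+$ lower order terms. Thus
\[
\eta=z_1^{d_2}z_2^{-d_1}=\pm4^{d_2-d_1}+O(X^{-1}).
\]
The conjugate of $\eta$ is $\eta^{-1}$, and both are integral over $\bbQ[X]$. So
$\eta+\eta^{-1}$ is a polynomial. It has degree zero, so $\eta$ is algebraic over
$\bbQ$. Being a Laurent series with rational coefficients, $\eta$ is then rational. So
it equals its conjugate, and $\eta=\pm1$. This forces $d_1=d_2$. The same argument
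applied to $z_1/z_2$ now shows that $z_1=\pm z_2$. So $u_1=\pm u_2$, and evaluating at
$0$ gives $u_1=u_2$, a contradiction.

Let $\Gamma$ be the Galois group of $K(z_1,\dots,z_d)$ over $K$. Each $\sigma\in\Gamma$
sends $z_i$ to $z_i^{\varepsilon_i(\sigma)}$, where by the claim the
$\varepsilon_i:\Gamma\to\{\pm1\}$ are distinct characters. A nontrivial rational relation
would give $\prod z_i^{n_i}=1$, with integers $n_i$ not all zero. Apply $\sigma$, raise
to the power $\varepsilon_l(\sigma)$, and multiply over $\sigma\in\Gamma$. By
orthogonality of characters, $z_l^{n_l\abs\Gamma}=1$. As $z_l$ is transcendental,
$n_l=0$ for each $l$, which is a contradiction.
\end{proof}

\begin{theorem}\label{T7.4}
$E(\br)$ is independent for all $\br\in\Delta_N$ outside a meager set of Lebesgue
measure zero.
\end{theorem}

\begin{proof}
Take a transcendental $p\in(0,1)$, and let $q_i=p^{N-i}$ for $1\le i\le N$. We claim
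that each $t_j$ is given by a nonconstant integer polynomial in $p$ with leading
coefficient $\pm1$ and no constant term. This is true of $q_1,\dots,q_{N-1}$. It is
preserved by $t\mapsto q_{i-1}+p_it$, because $p_i$ has leading coefficient $\pm1$ and
degree at least that of $q_{i-1}$, and $q_{i-1}$ has no constant term. So
Lemma~\ref{L7.3} applies to any finite set of the polynomials $1-2t_j$.

Let $n_0+\sum n_j\omega_j(\br)$ be a nontrivial finite integer combination. By
Lemmas~\ref{L7.2} and \ref{L7.3}, it has a nonzero limit along $\br(s)$. By
Lemma~\ref{L7.1}, it is therefore a nonzero real analytic function on the connected set
$\Delta_N$. Its zero set is closed, nowhere dense, and null. There are only countably
many such combinations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.2}]
Since $\sum r_i<1$, $E(\br)$ has measure zero, so it is not a Widom set. The first
assertion follows from Theorems~\ref{T7.4} and \ref{T1.1}. A self-similar measure obeys
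$\mu([x-\delta,x+\delta])\ge\delta^C$ for some $C$, all $x\in E(\br)$, and all small
$\delta$. So it is regular by the Stahl--Totik criterion $\Lambda^*$
\cite[Section~4.2]{ST}. The equilibrium measure is regular as well.
\end{proof}

\begin{remark}
For $N=2$, the proof gives more. If $r_1/r_2$ is fixed at any transcendental value, the
conclusion of Theorem~\ref{T1.2} holds for all but countably many values of
$r_1+r_2\in(0,1)$.
\end{remark}

\section{A Remark on the Middle Thirds Set}\label{s8}

A symmetric set is never independent if it has a gap, since gaps that are mirror images
have $\omega_j+\omega_{j'}=1$. These relations alone do not permit almost periodicity.

\begin{corollary}\label{C8.1}
Let $E=-E$ have measure zero, with $0\notin E$. Suppose that some even regular measure
with essential support $E$ has asymptotically almost periodic Jacobi parameters. Then
$1$ and the numbers $\omega_j$, taken over the gaps $I_j\subset(0,\infty)$, are linearly
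dependent over $\bbQ$.
\end{corollary}

\begin{proof}
The set $\tilde E=\{x^2\mid x\in E\}$ is regular and has measure zero, and
$\capa(\tilde E)=\capa(E)^2$. Its equilibrium measure is the image of $\omega$, so its
harmonic measures are the numbers $2\omega_j-1$ with $I_j\subset(0,\infty)$. The image
of the given measure under $x\mapsto x^2$ has Jacobi parameters
\[
\tilde a_n=a_{2n-1}a_{2n},\qquad\tilde b_n=a_{2n-2}^2+a_{2n-1}^2,
\]
where $a_0=0$. It is therefore regular, with asymptotically almost periodic parameters.
As $\tilde E$ is not a Widom set, Theorem~\ref{T1.1} shows that it is not independent.
\end{proof}

After a translation, this applies to the classical Cantor measure, which is regular
\cite{KrS}. So the conjecture for that measure can hold only if the harmonic measures of
the right half of the middle thirds set obey a rational relation. We do not expect such
a relation, but we cannot rule one out.

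\end{document}
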